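\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\val}{\operatorname{val}}
\newcommand{\seg}{\operatorname{seg}}
\newcommand{\head}[1]{\vspace{10pt}\noindent{\bf #1}}

\begin{document}
\baselineskip=14.5pt
\title[Lehn's series and Waring's problem]{Lehn's series in higher dimensions and Waring's problem for quaternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Segre integrals over Hilbert schemes of points compute degrees of secant varieties when the number of points is small compared with the positivity of the embedding. We show that one universal Segre series governs these degrees far beyond that range. In every dimension $m$, the series is built from nonnegative integers and converges. It gives the exact exponential growth rate of the degree of the $n^{th}$ secant variety of a Veronese or toric $m$-fold in $\PP^{N-1}$ for $n$ up to $N/2^{m-1}$. For threefolds, this is the whole range up to the generic rank, and the series is a quotient of theta series. As a consequence, a general form in four variables with $4n$ coefficients has $(9.289025\ldots+o(1))^n$ decompositions into $n$ powers of linear forms. The base is the reciprocal of Halphen's one-ninth constant.
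\end{abstract}
\maketitle

\noindent{\bf Sums of powers.} A general binary form of degree $2n-1$ is a sum of $n$ powers of linear forms in exactly one way. A form of degree $d$ in $m+1$ variables has $N=\binom{d+m}{m}$ coefficients. When $N=(m+1)n$, a general form has finitely many decompositions into $n$ powers, and there is at least one outside the exceptions listed in \cite{AH1}. To find their number is a classical problem. For ternary forms of degrees $5,7,8$, the answers are $1,5,16$, see \cite{RS}. For quaternary forms, the problem arises when $d$ is odd or $d\equiv 6 \bmod 8$. A cubic has a single decomposition, Sylvester's pentahedron. For a quintic, $101$ decompositions were found numerically in \cite{HOOS}.

Halphen's constant $\Lambda=0.1076539\ldots$ is the unique root in $(0,1)$ of
$$\sum_{k=0}^\infty(2k+1)^2(-q)^{k(k+1)/2}\,.$$
It is best known from the rational approximation of $e^{-x}$, see \cite[Section 4.5]{F}.

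\begin{theorem}\label{waring}
Let $d\to\infty$ through the degrees for which $n=\frac14\binom{d+3}{3}$ is an integer. The number of decompositions of a general complex quaternary form of degree $d$ into $n$ powers of linear forms is
$$\left(\frac1\Lambda+o(1)\right)^n,\qquad \frac1\Lambda=9.28902549\ldots\,.$$
\end{theorem}

The count is a secant degree. Let $V$ be a space of sections of a line bundle $L$ on a complex variety $X$ of dimension $m$. Consider systems of equations
$$\sum_{i=1}^n\xi_i(u_j)=a_j\,,\qquad u_j\in V,\quad a_j\in\C,\quad 1\le j\le (m+1)n\,,$$
for $n$ points $\xi_i$ in the total space of $L^{-1}$. We write $n!\,D_n(V)$ for the largest number of nondegenerate solutions of such a system. If the variety of $n$-secant $(n-1)$-planes has dimension $(m+1)n-1$, then $D_n(V)$ is its degree multiplied by the number of these planes through a general point.\footnote{For Veronese varieties below the generic rank, the second factor is $1$ with three exceptions \cite{COV}.} Otherwise $D_n(V)=0$. When $X$ is nonsingular and projective, and $L$ separates all subschemes of length $n$, we have\footnote{Here $X^{[n]}$ is the closure of the locus of reduced subschemes in the Hilbert scheme, and $L^{[n]}$ is the tautological bundle. Our convention for Segre classes is $s(\mathcal V)=1/c(\mathcal V^\vee)$.}
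\begin{equation}\label{segre}
D_n(H^0(L))=\int_{X^{[n]}}s_{mn}(L^{[n]})\,.
\end{equation}
For surfaces, the right side was conjectured by Lehn \cite{L} and determined by Marian--Oprea--Pandharipande and Voisin \cite{MOP1,V,MOP2}. Low cases for the plane appear earlier in \cite{ES}, and the higher rank theory is developed in \cite{GM}.

For forms of degree $d$, the hypothesis of \eqref{segre} means $n\le d+1$, whereas Waring's problem concerns $n$ of order $d^m$. Our main task is to bridge the two ranges.

\head{The leading series.} By \cite{R}, the generating function of the integrals \eqref{segre} is a product of universal series, one for each Chern number of $(X,L)$. We single out the first,
\begin{equation}\label{univ}
\sum_{n=0}^\infty z^n\int_{X^{[n]}}s_{mn}(L^{[n]})=G_m(z)^{L^m/m!}\cdots\,,
\end{equation}
and define a series $A_m(q)$ by the change of variables
$$G_m(z)=\frac1{A_m(q)}\,,\qquad z=\frac{q}{A_m(q)^{m+1}}\,.$$
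The formulas of \cite{MOP2} for curves and surfaces give $A_1=1-q$ and $A_2=1-2q$. From now on, $m\ge3$.

\begin{theorem}\label{pos}
There are nonnegative integers $W_n$, depending on $m$, such that
$$A_m(q)=1-\sum_{n=1}^\infty\big((m+1)n-1\big)W_n\,q^n\,.$$
The series has a positive radius of convergence.
\end{theorem}

The case $n=1$ of \eqref{univ} gives $W_1=(m-1)!$. For $0<\rho\le\frac1{m+1}$, set
$$h_m(\rho)=\inf_q\big\{-\rho\log q-(1-(m+1)\rho)\log A_m(q)\big\}\,,$$
where $q$ runs over the positive numbers at which $A_m$ converges and is positive. The function $h_m$ is concave and upper semicontinuous, hence continuous.

\begin{theorem}\label{toric}
Let $\Delta\subset\mathbb R^m$ be a convex polytope with nonempty interior. Let $V_d$ be spanned by the monomials with exponents in $d\Delta$, and let $N=\dim V_d$. If $d\to\infty$ and $n/N\to\rho$ with $0<\rho<2^{1-m}$, then
$$\frac1N\log D_n(V_d)\longrightarrow h_m(\rho)\,.$$
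\end{theorem}

\begin{theorem}\label{three}
With $\psi(y)=\sum_{k\ge0}y^{k(k+1)/2}$, we have
$$A_3(q)=\frac{1}{\psi(-q)^3}\sum_{k=0}^\infty(2k+1)^2(-q)^{k(k+1)/2}\,.$$
Equivalently, $1+\sum W_nq^n=\psi(-q)^{-2}=1+2q+3q^2+6q^3+11q^4+\ldots$ for $m=3$.
\end{theorem}

Toric degenerations were used to bound secant degrees from below by Sturmfels and Sullivant \cite{SS}, and to bound secant dimensions by Draisma \cite{D}. The bounds of \cite{SS} are rarely sharp, since points may collide in the limit. Postinghel \cite{P} studied the missing terms for two and three points on toric surfaces. We account for all collisions, without classifying them, by degenerating further until every limit is a linear space. The principle that an effective cycle specializes to one fixed by a solvable group is due to Hirschowitz \cite{H}. The matching upper bound comes from abelian varieties, through the degeneration of Debarre, Hulek and Spandaw \cite{DHS}. Theorem \ref{three} will be reduced to the wall-crossing formula of G\"ottsche, Nakajima and Yoshioka \cite{GNY}.

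We use three elementary properties of $D_n$. A finite subset of $\Z^m$ stands for the span of the corresponding monomials.
\begin{itemize}
\item[(a)] Passing to a subspace or to a locally uniform limit of spaces of sections cannot increase $D_n$, because nondegenerate solutions persist under perturbation.
\item[(b)] If an affine function $\phi$ is positive on $Q'\subset\Z^m$ and negative on $Q''\subset \Z^m$, then
$$D_{n'+n''}(Q'\cup Q'')\ge D_{n'}(Q')\,D_{n''}(Q'')\,.$$
Indeed, rescale $n''$ of the points so that their contribution to the monomial $x^a$ is multiplied by $s^{\phi(a)}$. The two groups decouple as $s\to0$.
\item[(c)] B\'ezout's theorem gives $D_n\le(m!\,N)^n/n!$ for a box with $N$ points.
\end{itemize}

\head{Clusters.} Let $E$ be an elliptic curve with flat local coordinate $c$. Let $P\subset\Z^{m-1}$ be a box with at least two points on each side. Its elements will be called {\it rows}. For line bundles $L,\mathcal N_1,\ldots,\mathcal N_{m-1}$ on $E$, set
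$$L_v=L\otimes\mathcal N_1^{v_1}\otimes\cdots\otimes\mathcal N_{m-1}^{v_{m-1}},\qquad r_v=\deg L_v,\qquad V=\bigoplus_{v\in P}H^0(E,L_v)\,.$$
Then $V$ is a space of sections on a torus bundle over $E$, with fiber coordinates $t$. In local trivializations, a sum of $n$ points is the tuple of distributions
\begin{equation}\label{sum}
f_v=\sum_{i=1}^ng_i\,t_i^v\,\delta_{c_i}\,,\qquad v\in P\,.
\end{equation}
By a distribution we mean a functional which factors through a finite subscheme. Its {\it length} is the rank of the form $(u,u')\mapsto f(uu')$.

Suppose that $s^{|v|^2}f_v\to\bar f_v$ along a family of sums \eqref{sum}, as $s\to0$. Then
\begin{equation}\label{rank}
\sum_v\operatorname{length}(\bar f_v)\le2^{m-1}n\,.
\end{equation}
To see this, let $v,v'$ run over one class modulo $2$. The bilinear form with blocks
$$s^{(|v|^2+|v'|^2)/2}\,f_{(v+v')/2}(uu')$$
has rank at most $n$. Its limit is block diagonal, with blocks $\bar f_v(uu')$.

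For $\lambda\in\Z_{\ge0}^P$, put $|\lambda|=\sum\lambda_v$. Let $J_\lambda$ be the space of tuples $(f_v)$ of distributions at $c=0$ with lengths at most $\lambda_v$. A {\it cluster} $\alpha$ consists of a size $n_\alpha\ge1$, a label $\lambda_\alpha$, and an irreducible closed cone
$$C_\alpha\subset J_{\lambda_\alpha},\qquad\dim C_\alpha=(m+1)n_\alpha-1\,,$$
invariant under changes of trivialization of $L$ and the $\mathcal N_j$. Let $\mathsf T_\lambda$ be the total space of
$$\bigoplus_v(L_v^{[\lambda_v]})^\vee\longrightarrow\prod_vE^{[\lambda_v]}\,.$$
As $c$ moves along $E$, the cone $C_\alpha$ sweeps out a variety $F_\alpha\subset\mathsf T_{\lambda_\alpha}$.

Addition defines a map $\mathsf T_{\lambda'}\times\mathsf T_{\lambda''}\to\mathsf T_{\lambda'+\lambda''}$. It is \'etale on the locus where the two collections of divisors are disjoint. We multiply cycles by restricting their exterior product to this locus, pushing forward, and taking the closure. A {\it system} is a sum $\kappa=\sum w_\alpha F_\alpha$ with positive integer coefficients and finitely many terms of each size. The part of $\exp\kappa$ of total size $n$ and total label $\lambda$ is an effective cycle $(\exp\kappa)_{n,\lambda}$ of dimension $(m+1)n$ in $\mathsf T_\lambda$.

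These cycles {\it factorize}: on the disjoint locus, $(\exp\kappa)_{n,\lambda'+\lambda''}$ pulls back to
$$\sum_{n'+n''=n}(\exp\kappa)_{n',\lambda'}\times(\exp\kappa)_{n'',\lambda''}\,.$$
Conversely, by induction, a collection of cycles which factorizes is the exponential of its components lying over a single point of $E$. Flat limits commute with \'etale pullback and exterior products, so they preserve factorization. All limits below are local on $E$ and compatible with translations and changes of trivialization. They therefore turn systems into systems, independently of the line bundles.

A conic cycle $\Gamma$ in $\mathsf T_\lambda$ has a Segre number $\seg\Gamma$, the top self-intersection of $\mathcal O(1)$ on its projectivization. It also has a degree $\deg\Gamma$, the number of its points over a general affine subspace of $V^\vee$ of codimension $\dim\Gamma$. The Segre number is constant in flat families. If $\lambda<r$, meaning $\lambda_v<r_v$ for all $v$, then $V$ generates the dual of the bundle $\mathsf T_\lambda$, and $\deg\Gamma=\seg\Gamma$.

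\begin{lemma}\label{clusters}
Each box $P$ carries a system $\kappa$ with the following properties.
\begin{itemize}
\item[(i)] Every cone is a linear space $C_\alpha=J_{\ell_\alpha}$, with
$$\ell_\alpha\le\lambda_\alpha,\qquad|\ell_\alpha|=(m+1)n_\alpha-1,\qquad|\lambda_\alpha|\le2^{m-1}n_\alpha\,.$$
\item[(ii)] We have $D_n(V)\ge\sum_{\lambda<r}\seg(\exp\kappa)_{n,\lambda}$, with equality if all $r_v>n$.
\item[(iii)] For each $n$ there is an $R$ such that the following holds for boxes with sides at least $R$. The label of a cluster of size at most $n$ has support of diameter at most $R$. The clusters of size at most $n$ with a given label, and their coefficients, depend only on the part of $P$ within distance $R$ of the support, compatibly with translations of $\Z^{m-1}$.
\item[(iv)] If $m=3$, the clusters of size one correspond to the triangles obtained by cutting each unit square of $P$ along its antidiagonal. For these, $w_\alpha=1$, and $\ell_\alpha=\lambda_\alpha$ is the indicator function of the three vertices.
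\end{itemize}
\end{lemma}

\noindent{\it Proof. Step 1: the toric limit.} Let $\Sigma_n$ be the closure of the sums \eqref{sum} in the bundle $\bigoplus_v(L_v^{[n]})^\vee$ over $E^{[n]}$. Its degree is $D_n(V)$. Multiply $f_v$ by $s^{|v|^2}$, and let $\Sigma_n^0$ be the limit cycle at $s=0$. The scaling acts on $V^\vee$, so $\deg\Sigma_n^0\le D_n(V)$, with equality if all $r_v>n$.

The cycles $\Sigma_n^0$ factorize over disjoint divisors. Their components over a single point form a system $\kappa_1$, in which we label each cone by the lengths of its general element. Thus
$$\deg\Sigma_n^0=\sum_\lambda\deg(\exp\kappa_1)_{n,\lambda}\,.$$
The labels satisfy $\lambda_v\le n$, and $|\lambda|\le2^{m-1}n$ by \eqref{rank}. Both bounds are additive, and hence persist through the remaining steps.

\vskip.05in
\noindent{\it Step 2: property} (iii) {\it for $\kappa_1$.} A point of $\Sigma_n^0$ over $c=0$ is the reduction of $(s^{|v|^2}f_v)$ for a sum \eqref{sum} defined over the field of Puiseux series in $s$. The valuation of a distribution is the least valuation of its values on $1,c,c^2,\ldots$. Let $y_i=-\frac12\val(t_i)\in\mathbb R^{m-1}$, and let $p_i$ be the point nearest to $y_i$ in the convex hull of $P$.

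Fix a coordinate $j$. Let $F$ be the part of \eqref{sum} on which $y_{ij}$ has a given value $y$, and let $p$ be the corresponding value of $p_{ij}$. We claim that
\begin{equation}\label{decay}
\val\big(s^{|v|^2}F_v\big)>0\qquad\text{when }|v_j-p|>n\,.
\end{equation}
Collect the rows with $v_j=a$, multiplied by $s^{|v|^2-a^2}$, into a vector $f(a)=\sum_it_{ij}^ae_i$. Define $F(a)$ similarly. The terms of $F$ are those for which $\tau_i=s^{2y}t_{ij}$ is a unit. Set
$$\Pi=\prod_{\val\tau_i=0}(T-\tau_i),\qquad\Pi'=\prod_{\val\tau_i>0}(T-\tau_i)\prod_{\val\tau_i<0}(1-T/\tau_i)\,.$$
Over the valuation ring, $T$ and $\Pi'$ are invertible modulo $\Pi$. Hence, for any integers $a,a_0$, some integral polynomial of degree less than $n$ is divisible by $\Pi'$ and congruent to $T^{a-a_0}$ modulo $\Pi$. Reading $T$ as the shift operator, we express $s^{2ya}F(a)$ as an integral combination of the vectors $s^{2ya'}f(a')$ with $a_0\le a'<a_0+n$. Choose this window inside $P$ and within distance $n$ of $p$. Since $\val f(a')\ge-a'^2$ there,
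$$\val\big(s^{a^2}F(a)\big)\ge(a-y)^2-\max_{a'}(a'-y)^2\,.$$
This proves \eqref{decay}. The estimate also applies when $v_j$ passes beyond a face of $P$ which is not at $p$.

Now take a general point of a cluster of size $n$. Suppose the numbers $p_{1j},\ldots,p_{nj}$ have a gap longer than $2n$. By \eqref{decay}, the parts of the sum on the two sides are separately integral. The point is then a sum of points of $\Sigma^0_{n'}$ and $\Sigma^0_{n''}$, both over $c=0$. Such sums depend on at most $(m+1)n-2$ parameters, a contradiction. Thus the $p_i$ and the support of the label lie in a set of diameter bounded in terms of $n$.

If a face of $P$ far from this set is moved outward, the new rows reduce to zero by \eqref{decay}. So the same Puiseux points reduce to a general point of the cluster for the two boxes. The coefficient of a cluster is the number of such points in a general transversal slice, and is also unchanged. Two boxes which agree near the support are compared through their intersection. Finally, a translation of $P$ changes $|v|^2$ by an affine function, which is absorbed into $g_i$ and $t_i$.

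\vskip.05in
\noindent{\it Step 3: scaling the rows.} Take the rows in lexicographic order. For each in turn, multiply $f_v$ by $s$, and replace the cycles $(\exp\kappa)_{n,\lambda}$ of the current system by their limits at $s=0$. As in Step 1, degrees do not increase, and they are unchanged if all $r_v>n$. At the end, every cone is invariant under independent scalings of the rows. Relabel each cone by the lengths of its general element, and call the result $\kappa_2$. Relabeling does not affect degrees, so $\kappa_2$ satisfies (ii).

For $m=3$, the size one cones of $\kappa_1$ are the quadrics $f_{00}f_{11}=f_{10}f_{01}$ of the unit squares. Scaling $f_{00}$ breaks each into two triangles. This gives (iv), which the next step does not disturb.

\vskip.05in
\noindent{\it Step 4: multiplying by units.} The labels now stay fixed. For $k=1,2,\ldots$, and for each row $v$ in lexicographic order, we perform the following operation. By induction, all cones are invariant under multiplication of $f_v$ by $e^{u(c)}$ with $\deg u<k$. Let $\kappa^s$ be obtained from the current system $\kappa$ by multiplying the $v^{th}$ entry of every cone by $e^{sc^k}$. The cycles $(\exp\kappa^s)_{n,\lambda}$ vary algebraically with $s\in\C$.

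The difference $c^k-(c-c_0)^k$ has degree less than $k$. Therefore, locally over the base of $\mathsf T_\lambda$, the cycle $(\exp\kappa^s)_{n,\lambda}$ is the image of $(\exp\kappa)_{n,\lambda}$ under the analytic automorphism $f_v\mapsto e^{sc^k}f_v$. The family is thus locally trivial over all of $\C$, including $s=0$. Replace it by its limit at $s=\infty$. The Segre numbers do not change. The limit is invariant under multiplication of $f_v$ by $e^{s_0c^k}$, since $s\mapsto s+s_0$ fixes $\infty$. Earlier invariances are kept, since all these multiplications commute.

Only finitely many operations affect a given size $n$, because $\lambda_v\le n$. In the resulting system $\kappa$, every cone is invariant under independent multiplication of the rows by units. This group has finitely many orbits in $J_\lambda$, with closures $J_\ell$ for $\ell\le\lambda$. We obtain (i) and (ii).

It remains to follow (iii) through Steps 3 and 4. The limits in $\mathsf T_\lambda$ involve only clusters with labels at most $\lambda$, and rows in the support of $\lambda$. So it suffices to bound diameters. Suppose that, at the start of a step, the labels of size at most $n$ have diameter at most $R_0$. If the support of $\lambda$ splits into two parts at distance more than $R_0$, then $(\exp\kappa)_{n,\lambda}$ is a sum of exterior products, and so are its successive limits. The two factors move independently along $E$, so no component lies over a single point. As $|\lambda|\le2^{m-1}n$, all new labels have diameter at most $2^{m-1}nR_0$. \qed

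\head{Positivity.} The Segre numbers of linear clusters are given by a formula of de Jonqui\`eres type. Introduce a variable $\eta_\alpha$ for each cluster of $\kappa$, and put $x_v=1+\sum_\alpha\ell_{\alpha,v}\eta_\alpha$.

\begin{lemma}\label{dj}
With $e_v=r_v-\sum_\alpha k_\alpha\ell_{\alpha,v}$, we have
$$\seg\prod_\alpha\frac{F_\alpha^{k_\alpha}}{k_\alpha!}=\operatorname{Coeff}_{\eta^k}\Big[H(\eta)\prod_vx_v^{e_v}\Big],\qquad H(\eta)=\sum_{I\subset P}\frac{H_I(\eta)}{\prod_{v\in I}x_v}\,.$$
The $H_I$ have nonnegative coefficients, do not depend on $k$ or $r$, and $H_\emptyset=1$.
\end{lemma}

\noindent{\it Proof.} We must integrate $\prod_vs\big(L_v^{[r_v-e_v]}\big)$ over $\prod E^{[k_\alpha]}$, pulled back along the maps $(Z_\alpha)\mapsto\sum\ell_{\alpha,v}Z_\alpha$. By \cite[Chapter VIII]{ACGH}, on $E^{[a]}$,
$$s(L^{[a]})=(1+\eta)^{\deg L-a}\Big(1+\frac{\zeta\zeta'}{1+\eta}\Big)\,.$$
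Here $\eta$ is the class of the divisors containing a given point, and $\zeta,\zeta'$ are the odd generators. We have $\int\eta^a=\int\eta^{a-1}\zeta\zeta'=1$. The three classes pull back to $\sum\ell_{\alpha,v}\eta_\alpha$, $\sum\ell_{\alpha,v}\zeta_\alpha$ and $\sum\ell_{\alpha,v}\zeta'_\alpha$. Expanding gives the formula, with
$$H_I=\sum_{|I'|=|I|}\det(\ell_{\alpha,v})_{\alpha\in I',\,v\in I}^2\prod_{\alpha\in I'}\eta_\alpha\,.$$
\qed

\vskip.1in
\noindent{\it Proof of the first assertion of Theorem \ref{pos}.} Let $P$ be a cube with $B$ points on each side, and take all $L_v=L$ of degree $r$. Then $V$ is a complete linear system on $X=E\times(\PP^1)^{m-1}$. Equation \eqref{segre} and the equality in Lemma \ref{clusters}(ii) hold for $r,B>n$. By Lemma \ref{dj} and Lagrange inversion in several variables \cite{G}, the generating series of the Segre numbers is
$$\prod_vx_v^{\,r}\cdot(\text{a series independent of }r),\qquad\text{where}\quad\eta_\alpha=w_\alpha z^{n_\alpha}\prod_vx_v^{-\ell_{\alpha,v}}\,.$$
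Work to a fixed order in $z$. By Lemma \ref{clusters}(iii), the coefficients of the $x_v$ are bounded independently of $B$, and all rows far from the boundary give the same series $x$. Let $W_n$ be the sum of the $w_\alpha$ over translation classes of interior clusters of size $n$. Then
$$x-1=\sum_n\big((m+1)n-1\big)W_n\,z^nx^{1-(m+1)n}\,.$$
On $X$, the exponent of $G_m$ in \eqref{univ} is $r(B-1)^{m-1}$, while the other Chern numbers are $r\cdot O(B^{m-2})$. We compare the terms linear in $r$ in the logarithms, and let $B\to\infty$. The outcome is $x=G_m$. Dividing the last display by $x$ gives the stated form of $A_m$. \qed

\head{Long boxes.} We now use clusters of bounded size in large numbers. Let $A^{(k)}$ be the truncation of $A_m$ to degrees at most $k$. For $q>0$ with $A^{(k)}(q)>0$, set
\begin{equation}\label{density}
p_0=A^{(k)}(q),\qquad\nu=-q\,\frac{dA^{(k)}}{dq},\qquad\rho=\frac{\nu}{p_0+(m+1)\nu}\,.
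\end{equation}
As $q$ goes from $0$ to the positive root of $A^{(k)}$, $\rho$ increases from $0$ to $\frac1{m+1}$.

\begin{lemma}\label{boxes}
Assume $\rho<2^{1-m}$ in \eqref{density}. There is a sequence of boxes in $\Z^m$, with $N$ points, and of integers $n$, such that $n/N\to\rho$ and
\begin{equation}\label{lower}
\liminf\frac1N\log D_n\ge-\rho\log q-(1-(m+1)\rho)\log p_0\,.
\end{equation}
For $m=3$, there is also a sequence of boxes with an even number of points on each side, such that
\begin{equation}\label{perfect}
\liminf\frac1N\log D_{N/4}\ge-\rho\log q+\frac\rho\nu(1-p_0)\log(1-p_0)\,.
\end{equation}
\end{lemma}

\noindent{\it Proof.} Consider the sections of multidegree $(2B-1,b,B-1,\ldots,B-1)$ on $(\PP^1)^m$, with $b$ odd and $B$ divisible by $6$. We let $b\to\infty$ first, and then $B\to\infty$. Let $E$ be a nonsingular curve of bidegree $(2,2)$ in the first two factors. Under deformation to the normal cone of $E$, the sections specialize to $\bigoplus_vH^0(L_v)$, where
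$$P=\{0,\ldots,B-1\}^{m-1},\qquad L_v=\mathcal O_E(2B-1-2v_1,\,b-2v_1)\,.$$
In particular, $r_v=r+O(B)$ with $r=2b$. By (a), we may use Lemma \ref{clusters}(ii).

A {\it marked cluster} is a pair $\mu=(\alpha,v)$ with $\ell_{\alpha,v}>0$. It has the size and label of $\alpha$, weight $w_\mu=w_\alpha\ell_{\alpha,v}$, and {\it usage} $\ell_\alpha+\mathbf 1_v$. The entries of the usage add up to $(m+1)n_\mu$. Choose $k_\mu$ copies of each $\mu$. Let $k_v$ be the number of clusters marked at $v$, and let $j_v$ be $r_v$ minus the total usage in row $v$. Then $e_v=j_v+k_v$. If all $j_v\ge0$ and the total label satisfies $\lambda<r$, the term $I=\emptyset$ of Lemma \ref{dj} yields
\begin{equation}\label{multi}
D_n\ge\prod_v\frac{(j_v+k_v)!}{j_v!}\prod_\mu\frac{w_\mu^{k_\mu}}{k_\mu!}\,,\qquad n=\sum k_\mu n_\mu\,.
\end{equation}

Use only sizes at most $k$, and take $R$ from Lemma \ref{clusters}(iii). Put $p_\mu=w_\mu q^{n_\mu}$. Over the clusters marked at an interior row,
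$$\sum p_\mu=1-p_0,\qquad\sum n_\mu p_\mu=\nu\,.$$
Choose $\chi:P\to[0,1]$ with Lipschitz constant $B^{-1/2}$, equal to $0$ within distance $3R$ of the boundary and to $1$ beyond distance $3R+\sqrt B$. For $\mu$ marked at $v$, set
$$k_\mu=\lfloor\chi(v)\,p_\mu U\rfloor,\qquad U=\rho r/\nu\,.$$
By translation invariance,
\begin{equation}\label{load}
\frac{j_v}r=1-(m+1)\rho\chi(v)+o(1),\qquad\frac{\lambda_v}r\le2^{m-1}\rho\chi(v)+o(1)\,,
\end{equation}
uniformly in $v$. So \eqref{multi} applies, and $n/N\to\rho$. Each row contributes a factor of at least $1$. For all but a vanishing proportion of the rows, $j_v\sim p_0U$ and $k_\mu\sim p_\mu U$. By Stirling's formula, the logarithm of the factor is then
$$-U(\nu\log q+p_0\log p_0)+o(r)\,.$$
This proves \eqref{lower}.

For $m=3$, we add marked triangles until all $j_v$ vanish. Partition $P$ into disjoint triangles, two in each $3\times2$ rectangle, and call them tiles. The usages $(2,1,1)$ of all marked triangles generate the lattice of vectors with sum divisible by $4$, which contains $(j_v)$. Those of the tiles generate a sublattice of finite index. After adding a number of triangles bounded in terms of $B$, we may thus assume that the remainders $j_1,j_2,j_3$ on each tile have sum divisible by $4$. Now add
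$$j_i-\tfrac14(j_1+j_2+j_3)$$
copies of the tile marked at its $i^{th}$ vertex. These numbers are positive by \eqref{load}, and all remainders become zero. In terms of the original $j_v$, the new total label is at most $r-\frac14j_v+o(r)<r_v$. Hence \eqref{multi} applies with $N=4n$.

The factor of a row is now a weighted multinomial coefficient. It is at least $k_v!\prod w_\mu^{k_\mu}/k_\mu!$, computed before the triangles were added. Stirling's formula gives \eqref{perfect}. \qed

\vskip.1in
\noindent{\it End of the proof of Theorem \ref{pos}.} Fix $\rho<2^{1-m}$, and let $q_k$ solve \eqref{density}. By (c), the right side of \eqref{lower} is bounded above independently of $k$. So $q_k$ and $A^{(k)}(q_k)$ stay away from zero. If $q_*$ is a limit point of the $q_k$, then every truncation of $A_m$ at $q_*$ is at least the corresponding upper limit of the $A^{(k)}(q_k)$. Thus $A_m$ converges at $q_*$ and is positive there. \qed

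\vskip.1in
The same argument shows that the right side of \eqref{lower} has upper limit at least $h_m(\rho)$ as $k\to\infty$.

\vskip.1in
\noindent{\it Proof of the lower bound in Theorem \ref{toric}.} Take $\rho'$ slightly larger than $\rho$. Fix a box with $N_0$ points and an integer $n_0$, such that $n_0/N_0$ is close to $\rho'$ and $\log D_{n_0}\ge N_0(h_m(\rho')-\epsilon)$. A grid of translates of the box covers all but $o(N)$ lattice points of $d\Delta$. Assign $n_0$ points to each of $\lfloor n/n_0\rfloor$ boxes, and put the remaining points in distinct unused boxes. Apply (a) and (b), and let $\epsilon\to0$, $\rho'\to\rho$. \qed

\head{Abelian varieties.} For the upper bound, we need a variety on which \eqref{segre} holds with $n$ proportional to $N$. The case $n=2$ of the next lemma is proved in \cite{DHS}.

\begin{lemma}\label{ample}
If $N>2^{m-1}n$, a general polarization of type $(1,\ldots,1,N)$ on an abelian $m$-fold separates all subschemes of length $n$.
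\end{lemma}

\noindent{\it Proof.} The property is open, so one example suffices. Let $\vartheta$ run over the theta functions of level $N$ on $E=\C/(\Z+\Z\tau)$, with period $1$. Choose $\beta\in\mathbb R^{m-1}$ such that $1,\beta_1,\ldots,\beta_{m-1}$ are rationally independent. For $0<s<1$, the functions
$$\sum_{v\in\Z^{m-1}}s^{|v|^2}\,t^v\,\vartheta(c+\beta\cdot v)$$
form a complete linear system of type $(1,\ldots,1,N)$. The abelian variety is the quotient of $\C\times(\C^*)^{m-1}$ by the transformations sending $(c,t)$ to
$$(c+1,t),\qquad(c+\tau,\,e^{2\pi iN\beta}t),\qquad(c+\beta_j,\,t_1,\ldots,s^2t_j,\ldots,t_{m-1})\,.$$

Suppose that, along a sequence $s\to0$, a nonzero functional $g$ on a subscheme of length $n$ kills all these functions. Lift the subscheme so that $c$ is bounded and $s\le|t_j|\le s^{-1}$. Pass to a subsequence for which the $c$-coordinates converge. After moving the lifts by fixed transformations, we may assume that limits congruent modulo $\Z+\Z\tau+\sum\Z\beta_j$ are equal. We still have $s^C\le|t_j|\le s^{-C}$ for some constant $C$.

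Define distributions on $\C$ by $f_v(u)=g(t^vu(c))$, and measure them by their values on $1,\ldots,c^{n-1}$. They do not all vanish. The characteristic polynomials of the $t_j$ give recursions of order $n$ in each coordinate of $v$. Therefore
$$\|f_v\|\le s^{-C'|v|}\max_{0\le v'_j<n}\|f_{v'}\|\,.$$
Normalize $g$ so that the largest $\|s^{|v|^2}f_v\|$ equals $1$. Along a subsequence, $(s^{|v|^2}f_v)$ converges, with summable bounds, to a nonzero tuple $(\bar f_v)$ having finitely many nonzero entries. The proof of \eqref{rank} applies unchanged. In the limit,
$$\sum_v\bar f_v\big(\vartheta(c+\beta\cdot v)\big)=0\qquad\text{for all }\vartheta\,.$$
By the choice of lifts, the translates of the $\bar f_v$ by $\beta\cdot v$ have disjoint supports in $E$. Their sum is a nonzero distribution of length at most $2^{m-1}n<N$. It kills all sections of a line bundle of degree $N$ on $E$, which is impossible. \qed

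\vskip.1in
\noindent{\it Proof of the upper bound in Theorem \ref{toric}.} On an abelian variety, only the first factor of \eqref{univ} survives. Assume $N>2^{m-1}n$, and put $j=N-(m+1)n>0$. By Lemma \ref{ample}, property (a) and Lagrange inversion, every polarization of type $(1,\ldots,1,N)$ satisfies
\begin{equation}\label{abel}
D_n\le\operatorname{Coeff}_{z^n}G_m^N=\frac Nj\operatorname{Coeff}_{q^n}A_m^{-j}\le\frac Nj\,q^{-n}A_m(q)^{-j}\,.
\end{equation}
The last inequality uses Theorem \ref{pos}, and holds for every $q$ in the definition of $h_m$.

Let $N=k^m$, and let $\Gamma$ be the kernel of the map $\Z^m\to\Z/N$ given by $a\mapsto\sum a_ik^{i-1}$. The theta functions
$$\sum_{\gamma\in\Gamma}s^{|a+\gamma|^2-|a|^2}x^{a+\gamma}$$
are sections of a polarization of type $(1,\ldots,1,N)$ on $(\C^*)^m/s^{2\Gamma}$. Each $\gamma\in\Gamma$ has the form $ku+u'$, where $u\in\Z^m$ and $u'=-(0,u_1,\ldots,u_{m-1})$. If $\gamma\ne0$ and all $|a_i|\le(k-3)/2$, then
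$$2|a\cdot\gamma|\le(k-3)(k+1)|u|^2<(k-1)^2|u|^2\le|\gamma|^2\,.$$
For such $a$, the theta function tends to $x^a$ as $s\to0$. By (a) and \eqref{abel}, the upper bound of the theorem holds when $\Delta$ is a cube.

In general, enclose $\Delta$ in a cube, and cut the cube along the facet hyperplanes of $\Delta$. Give every other piece a number of points with density tending to $\rho$. Property (b), the upper bound for the cube, and the lower bounds for the other pieces imply the upper bound for $\Delta$. \qed

\head{Threefolds.} To compute $A_3$, we degenerate a ruled threefold to a chain of scrolls.

\vskip.1in
\noindent{\it Proof of Theorem \ref{three}.} Fix $n$. Let $S$ be a $K3$ surface with a sufficiently ample line bundle $L$, and let $M\ge2n$ be even. On $S\times\PP^1$, with the line bundle $L\boxtimes\mathcal O(M)$, a sum of $n$ points is a sequence of distributions on $S$,
$$f_j=\sum_{i=1}^ng_it_i^j\delta_{y_i}\in H^0(L)^\vee,\qquad0\le j\le M\,.$$
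We multiply $f_j$ by $s^{j^2}$ and determine the limit of the cone over the secant variety.

For $\mathbf n=(n_1,\ldots,n_M)$ with sum $n$, choose general sets $Z_j\subset S$ of $n_j$ points, and put $Z_0=Z_{M+1}=\emptyset$. Let $Y_{\mathbf n}$ be the closure of the set of sequences with $f_j$ a combination of evaluations at $Z_j\cup Z_{j+1}$. It has dimension $4n$. We claim that the limit cycle is $\sum_{\mathbf n}[Y_{\mathbf n}]$.

Given any sequence of distributions $(f_j)$, place a copy of the local functions on $S$ at each vertex of the path $0,1,\ldots,M+1$. Pair the vertices $j$ and $j+1$ by $f_j(uu')$. We obtain a bilinear form between the even and the odd vertices. Call its rank the {\it rank} of the sequence. Every point of the limit has rank at most $n$. Indeed, $L$ separates subschemes of length $n$, so the $s^{j^2}f_j$ converge as distributions. The form of the limit sequence is the limit of the forms with blocks
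$$s^{2a^2-a}\,s^{2b^2+b}\,f_{a+b}(uu')=s^{(a-b)(a-b-1)}\,s^{(a+b)^2}f_{a+b}(uu'),\qquad0\le a,b\le M/2\,,$$
and these have rank at most $n$.

Define ideals $I_j$, with finite subschemes $Z_j$ of lengths $n_j$, by
$$I_0=\mathcal O_S,\qquad I_{j+1}=\{u:\ f_j(uI_j)=0\}\,.$$
Gaussian elimination from the vertex $0$ shows that the rank is $n_1+\ldots+n_{M+1}$. The distribution $f_j$ induces a surjection $\varphi:I_j\to T$, where $T$ is the dual of $\mathcal O_{Z_{j+1}}$, and is determined by $\varphi$ up to $n_j$ parameters.

For fixed $T$, the pairs $(Z_j,\varphi)$ form a nonsingular scheme of dimension $2n_j+n_{j+1}$, if there are any. To see this, present $I_j$ locally by a Hilbert--Burch matrix $\Phi$, so that $\varphi$ is a row vector with $\varphi\Phi=0$. Every first order perturbation $\Phi'$ deforms $Z_j$, and the obstruction to extending $\varphi$ is the class of $\varphi\Phi'$. The entries of $\varphi$ generate $T$, so these classes fill $\operatorname{Ext}^1(I_j,T)$. Since $\chi(I_j,T)=n_{j+1}$, the assertion follows. Moreover, if $Z_{j+1}$ is reduced, the general $Z_j$ avoids it. At a point of $Z_{j+1}$ we may take $\varphi=(1,0,\ldots,0)$, and perturb the other rows of $\Phi$ to an invertible matrix.

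By descending induction on $j$, the sequences with given lengths $n_j$ depend on at most
$$2n_{M+1}+\sum_{j=0}^M(3n_j+n_{j+1})=4\sum_{j=1}^{M+1}n_j-n_{M+1}$$
parameters. The same induction shows that the $Y_{\mathbf n}$ are the only components of dimension at least $4n$ in the locus of rank at most $n$.

A general point of $Y_{\mathbf n}$ has $n$ points in its support, so the $y_i$ cannot collide in a family converging to it. Each $y_i$ then contributes to two adjacent entries of the limit. These two coefficients, together with the $y_i$ and $s$, are local coordinates on the total space of the degeneration. Hence $Y_{\mathbf n}$ occurs with multiplicity one, and the claim is proved.

To find the degree of $Y_{\mathbf n}$, let $\mathcal I_j$ be the universal ideals over $\prod S^{[n_j]}$, with $\mathcal I_0=\mathcal I_{M+1}=\mathcal O$. Two ideals of finite colength on a nonsingular surface have no higher Tor. So, with $\pi$ the projection along $S$,
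$$\mathcal V_j=\pi_*(\mathcal I_j\otimes\mathcal I_{j+1}\otimes L)$$
is a vector bundle of rank $h^0(L)-n_j-n_{j+1}$. The conditions $f_j(I_jI_{j+1})=0$ define a section of $\bigoplus\mathcal V_j^\vee$ over $\prod S^{[n_j]}\times\bigoplus H^0(L)^\vee$. The expected dimension of its zero scheme is $4n$. These conditions force the rank to be at most $n$. The zero scheme has no point over the general point of $Y_{\mathbf n'}$ for $\mathbf n'\ne\mathbf n$. Over the general point of $Y_{\mathbf n}$ it has a single point, where the section is transverse. Thus the localized Euler class pushes forward to $[Y_{\mathbf n}]$. Working equivariantly for the scaling of $(f_j)$, we find
\begin{equation}\label{chain}
D_n=\sum_{\mathbf n}\deg Y_{\mathbf n}=\sum_{\mathbf n}\int_{\prod S^{[n_j]}}\prod_{j=0}^Mc(\mathcal V_j^\vee)\,.
\end{equation}
By \eqref{univ}, the coefficient of $M\cdot L^2$ in the logarithm of the generating series of \eqref{chain} is $\frac12\log G_3$.

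We compare the path with the cycle of length two,
$$\mathsf Z=\sum_{n_1,n_2}z^{n_1+n_2}\int_{S^{[n_1]}\times S^{[n_2]}}c\big(\mathbf R\pi_*(\mathcal I_1\otimes\mathcal I_2\otimes L)^\vee\big)^2\,.$$
The argument of \cite[Theorems 4.1 and 4.2]{EGL} gives a universal series $\Psi$ such that, for all even classes $\gamma_k$ on a surface,
$$\log\sum_nz^n\int_{S^{[n]}}\exp\Big(\sum_k\pi_*\big(\operatorname{ch}_k(\mathcal O_{\mathcal Z})\,\gamma_k\big)\Big)=\int_S\Psi\big(z,\gamma,c_1(S),c_2(S)\big)\,.$$
Here $\mathcal Z$ is the universal subscheme. By Grothendieck--Riemann--Roch, the logarithm of the factor attached to an edge has terms linear in $\operatorname{ch}\mathcal O_{\mathcal Z}$ at either end, and terms bilinear in the two. Separate the bilinear terms by the K\"unneth decomposition of the diagonal. The logarithm of either generating series becomes a sum of integrals over $S$, indexed by connected graphs mapping to the path or to the cycle. Each vertex of a graph carries a positive power of $z$, and each independent loop carries a factor $c_2(S)$. So only trees contribute to the coefficient of $L^2$. A tree mapping to the cycle lifts to the infinite path, uniquely up to even translations. Consequently, the coefficient of $L^2$ in $\log\mathsf Z$ is $\log G_3$.

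Since $c_1(S)=0$, a monomial $\gamma_{k_1}\gamma_{k_2}\cdots$ occurs in $\Psi$ only if $\sum k_i$ is even, for degree reasons. Hence $\mathsf Z$ is unchanged when $\mathcal I_1$ is replaced by its derived dual. By Serre duality, and since the dimension of the product is even, $\mathsf Z$ is the case $\xi=-L$ of
$$\sum_{n_1,n_2}z^{n_1+n_2}\int_{S^{[n_1]}\times S^{[n_2]}}\frac1{c(\mathcal A_+)\,c(\mathcal A_-^\vee)}\,,$$
$$\mathcal A_+=-\mathbf R\mathcal Hom_\pi(\mathcal I_1,\mathcal I_2(-\xi)),\qquad\mathcal A_-=-\mathbf R\mathcal Hom_\pi(\mathcal I_2,\mathcal I_1(\xi))\,.$$
Up to a monomial, this is the Donaldson wall-crossing series $\delta_{\xi,t}$ of \cite{GNY} without insertions. Our $z$ is $-(\Lambda/t)^4$ in the notation there. By \cite[Sections 4 and 5]{GNY}, the series is a universal product on every surface, and the factor depending on $\xi^2$ is $\mathsf a(y)^{-\xi^2}$, where
$$\mathsf a(y)=\frac{2y^{1/4}\,\big(2E_2(\tau)+\theta_{00}^4+\theta_{10}^4\big)}{3\,\theta_{00}\theta_{10}}\,,\qquad z=-\frac y{\mathsf a(y)^4}\,,\qquad y=e^{\pi i\tau}\,.$$
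Therefore $G_3=1/\mathsf a(y)$ and $A_3(q)=\mathsf a(-q)$. Finally, the classical identities
$$\theta_{00}\theta_{10}=2y^{1/4}\psi(y)^2,\qquad\theta_{00}^4+\theta_{10}^4=2E_2(\tau)-E_2(\tau/2),\qquad\psi(y)=\prod_{k\ge1}\frac{(1-y^{2k})^2}{1-y^k}$$
give $\mathsf a=(\psi+8y\psi')/\psi^3$, which is the stated formula. \qed

\vskip.1in
\noindent{\bf Remark.} The double point formula gives $\log G_3=6z-105z^2+\ldots$, in agreement with $W_1=2$ and $W_2=3$. Theorems \ref{pos} and \ref{three} were proved independently. The divisibility by $4n-1$ in
$$A_3=1-6q-21q^2-66q^3-165q^4-\ldots$$
is a check on both.

\head{Quaternary forms.} Let $V_d$ be the space of quaternary forms of degree $d$. We prove slightly more than Theorem \ref{waring}: if $4n\le N$ and $n/N\to\frac14$, then
$$\frac1N\log D_n(V_d)\longrightarrow h_3\left(\tfrac14\right)=-\tfrac14\log\Lambda\,.$$
The value of $h_3(\frac14)$ follows from Theorem \ref{three}, since $A_3$ converges for $|q|<1$ and has $\Lambda$ as its positive root.

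\vskip.1in
\noindent{\it Proof of Theorem \ref{waring}.} For the upper bound, enclose the simplex in a cube as before, but give the other pieces a density $\rho'<\frac14$. The density in the cube is then less than $\frac14$. Apply (b) and Theorem \ref{toric}, and let $\rho'\to\frac14$ using the continuity of $h_3$.

For the lower bound, let $q$ approach the root of $A^{(k)}$ in \eqref{perfect}. These roots decrease to $\Lambda$ as $k\to\infty$. So, for any $\epsilon>0$, there is a box with even sides and $N_0$ points such that
$$\log D_{N_0/4}\ge N_0\left(-\tfrac14\log\Lambda-\epsilon\right)\,.$$

Suppose first that $d$ is odd and $4n=N$. Cut the simplex of monomials of degree at most $d$ in three variables by the grid of translates of this box, based at the origin. Cut the incomplete boxes further along the grid of $2\times2\times2$ cubes. As $d$ is odd, each nonempty small piece is either a full cube or the four vertices of a unit simplex. The first has $D_2=1$, since a general $2\times2\times2$ tensor is uniquely a sum of two decomposable tensors. The second has $D_1=1$. The complete boxes contain all but $o(N)$ monomials, and (b) gives the lower bound.

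In general, fix an integer $a\ge2$. Write $d=2ak+e$ with $0\le e<2a$, and let $d'=2(a-1)k-1$. Use $n'=\frac14\dim V_{d'}$ points for the monomials of degree at most $d'$. The remaining monomials span the sections of
$$eH+2k\big(aH-(a-1)\mathsf E\big)$$
on the blowup of $\PP^3$ at a point, with hyperplane class $H$ and exceptional divisor $\mathsf E$. The class in parentheses is ample. By \cite[Theorem 1.1]{AH2}, general double points impose conditions of maximal rank on a fixed line bundle twisted by a high power of an ample one. For large $d$ we have $0\le4(n-n')\le N-4n'$, so Terracini's lemma gives $D_{n-n'}\ge1$ for these monomials. By (b), $D_n(V_d)\ge D_{n'}(V_{d'})$. Let $d\to\infty$, and then $a\to\infty$. \qed

\head{Other varieties.} Our results determine exponential rates. An exact formula for the number in Theorem \ref{waring} is not obtained here. For $m\ge4$, we have no closed form for $A_m$, and the range
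$$2^{1-m}\le\rho\le\tfrac1{m+1}$$
is left open. Its lower end is, asymptotically, the bound of Bernardi and Ranestad \cite{BR} for the length of a possibly nonreduced scheme whose span contains a general form.

We expect the toric hypothesis to be unnecessary.

\begin{conjecture}
Let $L$ be an ample line bundle on a nonsingular projective $m$-fold, and let $N=h^0(L^d)$. If $d\to\infty$ and $n/N\to\rho$ with $0<\rho<2^{1-m}$, then
$$\frac1N\log D_n\big(H^0(L^d)\big)\longrightarrow h_m(\rho)\,.$$
\end{conjecture}

\noindent The lower bound is a consequence of Theorem \ref{toric} and (a). For any polytope $\Delta$ in the interior of an Okounkov body of $L$, and for large $d$, every monomial in $d\Delta$ is the leading term of a section of $L^d$. Only the upper bound is in question.

\end{document}
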